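\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{example}[Thm]{Example}
\newtheorem*{intrormk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\renewcommand{\L}{\mathrm{L}}
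\newcommand{\K}{\mathrm{K}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\st}{st}

\title{Signatures and global semianalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that closures and unions of connected components of global semianalytic sets are again global semianalytic, in every dimension and without compactness assumptions. We deduce an analytic version of Mah\'e's theorem on signatures and connected components, with the optimal exponent, and we determine the number of inequalities needed to describe a basic open set generically. The proofs treat nonnegative functions as squares, in analogy with the positivity argument behind the comparison of L-theory and K-theory of $C^*$-algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

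The subject of this paper is the geometry of global analytic inequalities. A subset of a real analytic manifold $M$ is \emph{global semianalytic} if it is a finite Boolean combination of sets $\{f>0\}$ with $f$ analytic on all of $M$. Such sets are the analytic counterpart of semialgebraic sets. It is an old question whether, like these, they are stable under taking closures and connected components. Our aim is to answer it.

\L{}ojasiewicz \cite{Loj} showed that both operations preserve semianalytic sets, which need only have such a description near each point. The difficulty is to make do with finitely many functions on a noncompact manifold. Ruiz settled the case of sets with compact boundary, see \cite{Ruiz} and \cite[Chapter VIII]{ABR}. Without compactness, Castilla and Andradas \cite{CA} treated connected components on surfaces, and Acquistapace, Broglia and Shiota \cite{ABS} treated closures up to dimension three. To our knowledge the general case has remained open; see \cite{ABF} for a discussion. The usual approach goes through the Artin--Lang property for meromorphic functions, which is tied to Hilbert's 17th problem and is available in the literature in the compact case and for surfaces \cite{ABR,ADR,Ben}. We shall not need it.

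All manifolds below are Hausdorff, second countable and of constant finite dimension. We prove the following two theorems.

\begin{introthm}\label{ThmA}
Let $S$ be a global semianalytic subset of a real analytic manifold. Then the following sets are global semianalytic:
\begin{enumerate}
\item every union of connected components of $S$, finite or not;
\item the closure and the interior of $S$.
\end{enumerate}
\end{introthm}

We say that a statement holds \emph{generically} on a connected manifold if it holds outside the zero set of some nonzero analytic function.

\begin{introthm}\label{ThmB}
Let $M$ be a connected real analytic manifold of dimension $n\geq 1$.
\begin{enumerate}
\item Let $h\neq 0$ be analytic on $M$ and let $c\colon M\setminus\{h=0\}\to\Z$ be bounded and locally constant. Then there are nonzero analytic functions $a_1,\dots,a_r$ on $M$ such that, generically,
\[ 2^n c=\sign(a_1)+\dots+\sign(a_r).\]
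\item Every set $\{f_1>0,\dots,f_s>0\}$ with $f_i$ analytic on $M$ agrees generically with a set $\{g_1>0,\dots,g_n>0\}$ with $g_i$ analytic on $M$.
\end{enumerate}
Neither $2^n$ in \textup{(1)} nor $n$ in \textup{(2)} can be lowered, for any $M$.
\end{introthm}

\begin{intrormk}
The right hand side in (1) is the signature of the quadratic form $\langle a_1,\dots,a_r\rangle$. So (1) is an analytic relative of Mah\'e's theorem \cite{Mahe} that signatures separate the components of a real affine variety; see \cite{KSW,BL} for quantitative results in the algebraic setting. Part (2) is the analytic form of Br\"ocker's bound for function fields \cite{Brocker}.
\end{intrormk}

\subsection*{$C^*$-algebras and meromorphic functions}
Our use of positivity echoes the comparison of L-theory and K-theory by Land, Nikolaus and Schlichting \cite{LNS}, which builds on work of Karoubi \cite{Karoubi}. Two facts underlie that comparison. First, positive forms over a $C^*$-algebra are standard, so that the signature identifies $\L_0$ with $\K_0$. Second, a form over a Banach algebra is unchanged by small perturbations, which is the source of the homotopy invariance of L-theory. For an algebra of continuous functions, these facts say in particular that an open and closed set is cut out by the sign of one function, and that any close approximation of this function will do.

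Fields of meromorphic functions have neither property. We impose the first by treating all nonnegative functions as squares. The second has a loose non-archimedean analogue: a signature which is not controlled by uniform approximation is automatically continuous for the adic topology along a subvariety of smaller dimension (Proposition~\ref{prop:extension}). This makes an induction on the dimension possible. Approximation along discrete sets is familiar from the work on surfaces \cite{CA,ADR}; here points are replaced by subvarieties of any dimension.

The first outcome of the induction is the next result, on which Theorems~\ref{ThmA} and \ref{ThmB} rest. Let $Z$ be an irreducible subvariety of a Stein neighbourhood of $\R^N$ in $\C^N$, in the sense of Section~\ref{sec:sub}. Write $\cX(Z)$ for the space of those orderings of its field of real meromorphic functions in which every function that is nonnegative on $Z(\R)$ is nonnegative.

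\begin{introthm}\label{ThmC}
Finitely many holomorphic functions that are all positive at some ordering in $\cX(Z)$ are all positive at some point of $Z(\R)$. Moreover, the stability index of $\cX(Z)$ is at most $\dim Z$.
\end{introthm}

\section{Preliminaries}

We collect what we need about orderings, about Stein algebras, and about Taylor expansion along a subvariety.

\subsection{Orderings and signatures}
For a field $K$ of characteristic zero and a subset $T\subseteq K$, let $\cX(K,T)$ be the compact, totally disconnected space of orderings of $K$ in which $T$ is nonnegative. Its \emph{basic} subsets are the sets $\{g_1>0,\dots,g_s>0\}$. A \emph{fan} is a nonempty finite set of orderings whose sign characters are closed under products of three. A fan has $2^s$ elements for some $s$, and then there are $s$ elements of $K$ that take each combination of signs on it exactly once.

We use the following classical results. All but the first are due to Br\"ocker; see \cite{Brocker}, \cite[\S\S 12--13]{Lam} and \cite[Chapters IV and VI]{ABR}.
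\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} The set $\{g_1>0,\dots,g_s>0\}$ is empty if and only if $(g_1\cdots g_s)^2+\sum_{\nu\in\{0,1\}^s}\tau_\nu g^\nu=0$ for some $\tau_\nu$ in the preordering generated by $T$.
\item\label{O2} All fans in $\cX(K,T)$ have at most $2^s$ elements if and only if, for each continuous $c\colon\cX(K,T)\to\Z$, the function $2^sc$ is the signature of a quadratic form over $K$. For $s\geq1$ this holds if and only if each basic set can be written with $s$ inequalities. One then says that the \emph{stability index} satisfies $\st\cX(K,T)\leq s$.
\item\label{O3} For every fan there is a valuation ring of $K$ which is convex for all orderings in the fan, and on whose residue field they induce at most two orderings.
\item\label{O4} For each $s\geq 1$ there is a number $t(s)$ such that, whenever $\st\cX(K,T)\leq s$, every open and closed subset of $\cX(K,T)$ is a union of at most $t(s)$ basic sets.
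\item\label{O5} The space of orderings of a function field in $m$ variables over a real closed field has stability index at most $m$.
\end{enumerate}
We write $k_\beta$ for the real closure of a field $k$ at an ordering $\beta$.

\begin{Lemma}\label{lem:stability}
Let $T\subseteq k$ and suppose that $\st\cX(k',T)\leq d$ for all finite extensions $k'$ of $k$. Then $\st\cX(K,T)\leq d+m$ in each of the following cases:
\begin{enumerate}
\item $K$ is finitely generated over $k$, of transcendence degree $m$;
\item $K=\Frac B$, where $B$ is a complete noetherian local domain of dimension $m$ with coefficient field $k$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $c\colon\cX(K,T)\to\Z$ be continuous and let $\beta\in\cX(k,T)$. By \ref{O5}, the pullback of $2^mc$ is the signature of a form $\varphi$ over $K\otimes_kk_\beta$. This form is defined over $K\otimes_k k'$ for a finite subextension $k'$ of $k_\beta$. By compactness, $\sign\varphi=2^mc$ holds above an open and closed neighbourhood $E'\subseteq\cX(k',T)$ of the ordering induced by $k_\beta$. We may assume that $E'$ maps bijectively onto an open and closed neighbourhood $E$ of $\beta$. Choose a form $\xi$ over $k'$ with signature $2^d\chi_{E'}$.

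The signature of a trace transfer at an ordering is the sum of the signatures at the extensions of that ordering. So the transfer of $\xi\otimes\varphi$ to $K$ has signature $2^{d+m}c$ above $E$ and $0$ elsewhere. The same construction applies to every open and closed subset of $E$. Partition $\cX(k,T)$ into finitely many such sets and add up the resulting forms.

(2) Let $\Phi\subseteq \cX(K,T)$ be a fan and let $f_1,\dots,f_s\in B\setminus\{0\}$ distinguish its elements. Take $V$ as in \ref{O3} and let $V_1$ be the ring generated by $V$ and $k$. For each ordering in $\Phi$, the ring $V_1$ is the larger of $V$ and the convex hull of $k$. The latter dominates $B$, because $1-a^2$ is a square for all $a$ in the maximal ideal of $B$.

By \cite{Hironaka} there is a proper birational map $W\to\Spec B$ with $W$ regular, on which $f_1\cdots f_s$ defines a simple normal crossings divisor. Let $x\in W$ be the centre of $V_1$ and put $a=\dim\cO_{W,x}$. In $\cO_{W,x}$, each $f_i$ is a unit times a monomial in $a$ parameters. Hence $|\Phi|\leq 2^a|\Phi_x|$, where $\Phi_x\subseteq\cX(\kappa(x),T)$ is the fan induced on the residue field. If $x$ lies over the closed point of $\Spec B$, then $\kappa(x)$ is finitely generated over $k$ of transcendence degree at most $m-a$, and $|\Phi_x|\leq2^{d+m-a}$ by (1). Otherwise $a\leq m-1$ and $V_1=V$, so that $|\Phi_x|\leq 2$. In both cases $|\Phi|\leq 2^{d+m}$.
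\end{proof}

\subsection{Subvarieties}\label{sec:sub}
From now on $\Omega$ is a connected Stein open neighbourhood of $\R^N$ in $\C^N$, stable under conjugation. Let $\cO$ be the Fr\'echet algebra of holomorphic functions on $\Omega$ that are real on $\R^N$. A \emph{subvariety} is a closed analytic subset $Z\subseteq\Omega$ that is stable under conjugation. Irreducibility and components are understood among subvarieties, and dimensions are complex dimensions. We put $Z(\R)=Z\cap\R^N$ and write $I(Z)\subseteq\cO$ for the ideal of $Z$. Let $\Sigma_Z$ be the set of functions in $\cO$ that vanish identically on no component of $Z$. For irreducible $Z$ we set
\[ k(Z)=\Frac(\cO/I(Z)),\qquad T(Z)=\{f\in\cO : f\geq0\text{ on }Z(\R)\},\qquad \cX(Z)=\cX(k(Z),T(Z)).\]

The first four of the following facts are standard consequences of Cartan's Theorems A and B, see \cite{GR,Forster}.
\begin{enumerate}[label=(S\arabic*)]
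\item\label{S1} Each subvariety is the zero set of finitely many elements of $\cO$. Membership in a finitely generated ideal of $\cO$ can be tested on stalks.
\item\label{S2} A conjugation-stable coherent ideal sheaf whose zero set contains no component of $Z$ has a section in $\Sigma_Z$. Indeed, prescribe the value $1$ at a suitable point of each component.
\item\label{S3} For irreducible $Y$, the local ring $\cO_{I(Y)}$ is noetherian, and its primes are the ideals of the irreducible subvarieties containing $Y$. Indeed, given an ideal $J$ and a point $p\in Y$, finitely many $a_i\in J$ generate $J$ in the stalk at $p$. By \ref{S1} and \ref{S2}, each element of $J$ is then multiplied into $(a_i)$ by a function that does not vanish at $p$. This gives the first claim and, together with R\"uckert's Nullstellensatz, the second.
\item\label{S4} A finite extension of $k(Z)$ has the form $k(Z')$, where $Z'\subseteq Z\times\C\subseteq\Omega\times\C$ is defined by a monic minimal polynomial $P\in\cO[u]$. Indeed, by Weierstrass division the ring of $Z'$ is $(\cO/I(Z))[u]/(P)$.
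\item\label{S5} For continuous functions $\varphi$ and $\epsilon>0$ on $\R^N$ there is an $f\in\cO$ with $|f-\varphi|<\epsilon$ on $\R^N$ \cite{Scheinberg}. In particular, every continuous function is bounded above by an element of $\cO$, and two disjoint closed sets are separated by the sign of an element of $\cO$.
\end{enumerate}

\begin{Lemma}\label{lem:newton}
Let $Z$ be a subvariety of pure codimension $c$ and let $h\in\Sigma_Z$. There are a linear subspace $L\subseteq\R^N$ of dimension $c$, functions $e=(e_1,\dots,e_c)$ in $I(Z)$, a multiple $\Delta\in\Sigma_Z$ of $h$, and $\mu\in\cO$ with $\mu\geq1$ on $\R^N$, having the following properties.
\begin{enumerate}
\item Where $\Delta\neq0$, the zero set of $e$ is $Z$ and the derivative of $e$ along $L$ is invertible.
\item On $U=\{x\in\R^N:\mu|e|<\Delta^2\}$ there is a continuous map $r\colon U\to Z(\R)\setminus\{\Delta=0\}$ with
\[ r(x)-x\in L,\qquad |r(x)-x|\leq \mu(x)\,|e(x)|/|\Delta(x)|.\]
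\end{enumerate}
\end{Lemma}
\begin{proof}
Pick a smooth point on each component of $Z$. By Baire's theorem there is an $L$ whose complexification is transverse to $Z$ at all of them. By interpolation there are $e_i\in I(Z)$ with independent differentials at these points. The Jacobian determinant $J$ of $e$ along $L$ then lies in $\Sigma_Z$. The zero set of $e$ is the union of $Z$ and a subvariety $Z''$ containing no component of $Z$. Put $\Delta=hJt$ with $t\in I(Z'')\cap\Sigma_Z$. This gives (1).

On the unit ball around $x$, the derivatives of $e$ and $\Delta$ of order at most two are bounded by a continuous function of $x$. The inverse of the derivative of $e$ along $L$ at $x$ is bounded by a continuous function divided by $|\Delta(x)|$. Choose a continuous function $\mu_0$ and then $\mu$ sufficiently large. For $x\in U$, the contraction principle gives exactly one zero $r(x)$ of $e$ in the ball of radius $|\Delta(x)|/\mu_0(x)$ around $x$ in $x+L$. It satisfies the stated estimate, and $\Delta$ has no zero on this ball. Uniqueness gives continuity.
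\end{proof}

\subsection{Taylor expansion}\label{sec:taylor}
Let $Y$ be a subvariety of pure dimension $d<N$ with components $Y_j$. Put $k_j=k(Y_j)$ and $T_j=T(Y_j)$. Apply Lemma~\ref{lem:newton} to $Y$, and write $w$ for the resulting equations. Let $y=(y_1,\dots,y_c)$ be orthonormal coordinates on $L$, with $c=N-d$, and put $|y|^2=\sum y_i^2$. Expanding $f(b+y)$ for $b\in Y_j$ defines a homomorphism
\[ \cO\longrightarrow R_j=k_j[[y]],\qquad f\longmapsto\sum_\nu \frac{(\partial^\nu f)|_{Y_j}}{\nu!}\,y^\nu .\]
It identifies $R_j$ with the completion of $\cO_{I(Y_j)}$, since $w$ generates the maximal ideal of this ring and maps to a regular system of parameters. Let $\fm_j$ be the maximal ideal of $R_j$, and put
\[ R=\prod_jR_j .\]
Elements of $\Sigma_Y$ are units in $R$. Let $R^+\subseteq R$ be the product of the preorderings of the rings $R_j$ generated by the constants $T_j\subseteq k_j$.

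\emph{Exponents may vary with $j$.} For a sequence $l=(l_j)$ of positive integers and $g\in R$, we write $g^l=(g_j^{l_j})_j$ and $\fm^l=\prod_j\fm_j^{l_j}$. We let $g^{[l]}\in\prod_jk_j[y]$ be the truncation of $g$ to degrees at most $l_j$. A finitely generated ideal $I\subseteq\cO$ is called \emph{open} if $IR$ contains some $\fm^l$.

\begin{Lemma}\label{lem:approx}
Let $l$ be a sequence of positive integers.
\begin{enumerate}
\item For $g\in R$ there are $f\in\cO$ and $s\in\Sigma_Y$, with $s\geq0$ on $\R^N$, such that $f/s-g\in\fm^l$. If $g\in R^+$, one can also arrange that $f\geq0$ on $\R^N$.
\item There is an open ideal $I$ with $IR\subseteq\fm^l$. Every finitely generated ideal whose zero set has dimension at most $d$ is open. For open $I$, the map $\Sigma_Y^{-1}(\cO/I)\to R/IR$ is an isomorphism.
\item If $g\in\fm^{l+1}$, then $|y|^{2l}-g^2\in R^+$.
\end{enumerate}
\end{Lemma}
\begin{proof}
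(1) For each $j$ there are $f_j\in\cO$ and $s_j\in \cO\setminus I(Y_j)$ with $f_j/s_j^2\equiv g_j$ modulo $\fm_j^{l_j}$. We claim that $f_j$ can be taken nonnegative on $\R^N$ if $g\in R^+$. As $\cO_{I(Y_j)}$ is dense in $R_j$, it suffices to show that each constant $a\in T_j\setminus I(Y_j)$ is a square in $R_j$ times a function that is nonnegative on $\R^N$.

Let $e,\Delta,\mu,U,r$ be the data of Lemma~\ref{lem:newton} for $Y_j$, and suppose $a(x)<0$. If $x\notin U$, then $\Delta^4\leq\mu^2|e|^2$ at $x$. If $x\in U$, then $a(r(x))\geq0$, so $|\Delta a|$ is at most a continuous function times $|e|$ at $x$. Hence $\Delta^4a^3+\mu'|e|^2\geq0$ on $\R^N$ for some $\mu'\in\cO$. This function and the constant $a$ are units of $R_j$ whose residues differ by a square, so they differ by a square. The claim follows.

By \ref{S2} there are $\varphi_j\in\cO\setminus I(Y_j)$ vanishing to order $l_i$ along $Y_i$ for all $i\neq j$. For sufficiently small $\epsilon_j>0$ the series
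\[ f=\sum_j\epsilon_j\varphi_j^2f_j,\qquad s=\sum_j\epsilon_j\varphi_j^2s_j^2\]
converge in $\cO$. Modulo $\fm_j^{l_j}$ only their $j$th terms survive, so $f$ and $s$ are as required.

(2) By (1) there are $u_i\in\cO$ congruent modulo $\fm^{l+1}$ to a unit times $y_i^{l}$, for $1\leq i\leq c$. They generate an open ideal $I$ with $IR\subseteq\fm^l$. The second assertion follows from \ref{S3}. In the third, surjectivity follows from (1). If $a\in\cO$ lies in $IR$, then $a\in I\cO_{I(Y_j)}$ for all $j$. So the zero set of the ideal sheaf $(I:a)$ contains no $Y_j$, and $sa\in I$ for some $s\in\Sigma_Y$ by \ref{S1} and \ref{S2}.

(3) Write $g_j=\sum_{|\nu|=l_j}y^\nu a_\nu$ with $a_\nu\in\fm_j$, and put $\sigma=\sum_{|\nu|=l_j} y^{2\nu}$. Then
\[ |y|^{2l_j}-g_j^2=\big(|y|^{2l_j}-\sigma\big)+\sigma\Big(1-\sum a_\nu^2\Big)+\Big(\sigma\sum a_\nu^2-g_j^2\Big).\]
The first term is a sum of squares by the multinomial theorem, the second because $1-\sum a_\nu^2$ is a square, and the third by Lagrange's identity.
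\end{proof}

\section{Proof of Theorem \ref{ThmC}}\label{sec:C}

Here is the statement to be proved, in the notation just introduced.

\begin{Thm}\label{thm:C}
Let $Z$ be an irreducible subvariety of dimension $n$.
\begin{enumerate}
\item If $f_1,\dots,f_s\in\cO$ are positive at some $\alpha\in\cX(Z)$, then they are all positive at some point of $Z(\R)$.
\item We have $\st\cX(Z)\leq n$.
\end{enumerate}
\end{Thm}

We begin with the continuity statement announced in the introduction. For use in the next section we allow reducible subvarieties. So let $Z$ be of pure dimension $n$, let $\fs\supseteq I(Z)$ be a prime ideal of $\cO$ disjoint from $\Sigma_Z$, and put $F=\Frac(\cO/\fs)$. Call an ordering of $F$ \emph{positive} if every function that is nonnegative on $Z(\R)$ is nonnegative in it. Call it \emph{bounded} if the convex hull of the image of $\cO$ is all of $F$.

\begin{Prop}\label{prop:extension}
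Let $V\neq F$ be a valuation ring of $F$ containing $\cO/\fs$, and let $\widehat F$ be the completion of $F$ for the topology defined by $V$. There are a subvariety $Y\subseteq Z$ of pure dimension $d<n$ and a homomorphism of $\cO$-algebras
\[ \psi\colon R=\prod_jk_j[[y]]\longrightarrow\widehat F\]
with the following properties. For every positive ordering of $F$ in which $V$ is convex, extended to $\widehat F$ by continuity,
\begin{enumerate}
\item $\psi$ is nonnegative on $R^+$;
\item the elements $\psi(|y|^{2l})$ are positive, and every positive element of $\widehat F$ exceeds one of them.
\end{enumerate}
\end{Prop}
\begin{proof}
Every nonzero element of $\cO/\fs$ comes from $\Sigma_Z$. Indeed, given $f\notin\fs$, choose $u\in\cO$ vanishing identically on exactly those components of $Z$ on which $f$ does not. Then $fu\in I(Z)$, so $u\in\fs$, and $f+u\in\Sigma_Z$.

Let $V'$ be a valuation ring with $V\subseteq V'\neq F$, and let $\fp(V')\subseteq\cO$ be the preimage of its maximal ideal. This prime is strictly larger than $\fs$, so it meets $\Sigma_Z$. Let $\delta(V')$ be the least dimension of the zero set of a finitely generated ideal contained in $\fp(V')$. By \ref{S1} we have $0\leq\delta(V')<n$, and $\delta(V')$ can only grow with $V'$. Passing from $V$ to $V'$ changes neither the topology nor convexity. We may therefore assume that $\delta(V')=d$ is the same for all $V'$, including $V$.

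Choose a finitely generated ideal $I_0\subseteq\fp(V)$ whose zero set has dimension $d$ and lies in $Z$. Let $Y$ be the union of the $d$-dimensional components of this zero set. By minimality of $d$, the set $\Sigma_Y$ does not meet $\fp(V)$. So we have a map $\Sigma_Y^{-1}\cO\to V$.

We claim that the ideals $IV$, for $I$ open, are nonzero and form a basis of neighbourhoods of $0$. For any $l$, \ref{S2} provides an $a\in\Sigma_Z$ with image in $\fm^l$. If $\fm^l\subseteq IR$, then $a\in\Sigma_Y^{-1}I$ by Lemma~\ref{lem:approx}(2), and hence $IV\neq0$. Next, the ideals $IV$ are principal and closed under products, and $I_0V\neq V$. Their intersection $\fq$ is therefore a prime ideal of $V$. If $\fq\neq0$, then $\fp(V_\fq)$ contains a finitely generated ideal $I_1$ with $d$-dimensional zero set. This ideal is open, so $I_1V\subseteq\fq\subseteq I_1^2V$. That is impossible for a nonzero proper principal ideal. Thus $\fq=0$. As the ideals of $V$ are totally ordered, the claim follows.

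Using Lemma~\ref{lem:approx}(2), we define $\psi$ as the composite
\[ R=\varprojlim_I R/IR\cong\varprojlim_I\Sigma_Y^{-1}(\cO/I)\longrightarrow\varprojlim_I V/IV\subseteq\widehat F .\]
By construction, $\psi(\fm^l)$ tends to $0$ as $l$ grows. By Lemma~\ref{lem:approx}(1), an element of $\psi(R^+)$ is a limit of quotients of nonnegative functions, which proves (1). For (2), it remains to see that $\psi(|y|^{2l})\neq0$. Choose $a\in\Sigma_Z$ with image in $\fm^{l+1}$. Then $\psi(|y|^{2l})\geq a^2>0$ by (1) and Lemma~\ref{lem:approx}(3).
\end{proof}

\begin{Cor}\label{cor:fields}
In the situation of Proposition~\ref{prop:extension}, assume that $V$ is convex in some positive ordering. Let either $R_j'=k_j[y]$ for all $j$, or $R_j'=k_j[[y]]$ for all $j$. There are finite sets $W_j$ of primes of $R_j'$, all with quotients of the same dimension $m$, such that the restriction of $\psi$ to $\prod_jR_j'$ factors through the product of residue fields
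\[ K=\prod_j\prod_{\fw\in W_j}\kappa(\fw).\]
In the power series case $m\leq n-d$. Moreover, suppose $g_1,\dots,g_s\in K$ have positive images under $\psi$ for one of the orderings in Proposition~\ref{prop:extension}. Then there are $j$ and $\fw\in W_j$ such that $\{g_1>0,\dots,g_s>0\}\subseteq\cX(\kappa(\fw),T_j)$ is nonempty.
\end{Cor}
\begin{proof}
First we show that $\psi(g)\neq0$ implies $\psi(g^{a})\neq0$ for every sequence $a=(a_j)$. Choose $l$ with $\psi(g^2)>\psi(|y|^{2l})$. The element $g^{2a}-|y|^{2la}$ is the product of $g^2-|y|^{2l}$ and an element of $R^+$. Hence $\psi(g^{2a})\geq\psi(|y|^{2la})>0$.

A finitely generated ideal $J$ of $\prod_jR_j'$ is the product of its images $J_j$. Choose such a $J$ in the kernel of $\psi$ for which $m=\max_j\dim R_j'/J_j$ is minimal. In the power series case the kernel contains equations for $Z$, so $m\leq n-d$ by \ref{S3}. Let $W_j$ be the set of primes containing $J_j$ whose quotient has dimension $m$. By minimality of $m$, a family $(t_j)$ with $t_j$ outside all primes of $W_j$ is not in the kernel. So $\psi$ factors through the product of the artinian rings $(R_j'/J_j)_\fw$. By the first paragraph it kills all families of nilpotent elements, and therefore it factors through $K$.

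The induced map on $K$ is nonnegative on the product of the preorderings generated by the $T_j$. To see this, clear denominators by squares, use squares of elements lying in all primes of $W_j$ but one to separate the factors, and apply Proposition~\ref{prop:extension}(1). If the basic set were empty for all $j$ and $\fw$, the identities \ref{O1} would combine to one identity in $K$. Applying $\psi$ to it gives a contradiction.
\end{proof}

The induction hypothesis will be used through the next lemma.

\begin{Lemma}\label{lem:transfer}
Assume Theorem~\ref{thm:C} in dimension $d$, for all $N$ and $\Omega$. Let $Y$ be irreducible of dimension $d$.
\begin{enumerate}
\item A first order statement about ordered fields, with parameters in $\cO$, holds in $k(Y)_\beta$ for all $\beta\in\cX(Y)$ if and only if it holds in $\R$ at all points of $Y(\R)$ outside some proper subvariety of $Y$.
\item We have $\st\cX(k',T(Y))\leq d$ for every finite extension $k'$ of $k(Y)$.
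\end{enumerate}
\end{Lemma}
\begin{proof}
(1) By Tarski's theorem, the truth of the statement depends only on the signs of finitely many elements of $\cO\setminus I(Y)$. Suppose a pattern of nonzero signs occurs at an ordering in $\cX(Y)$. Then it occurs at a real point outside any given proper subvariety, by Theorem~\ref{thm:C}(1) with one more inequality $t^2>0$. Conversely, if it occurs at a smooth real point, it occurs on a Zariski dense subset of $Y$. This rules out an identity \ref{O1}, so it occurs at an ordering.

(2) Write $k'=k(Y')$ as in \ref{S4}. An element of $T(Y')$ is represented by some $f\in\cO[u]$ such that, at each point of $Y(\R)$, it is nonnegative on all real roots of $P$. By (1), the same holds in $k(Y)_\beta$ for all $\beta\in\cX(Y)$. Hence $\cX(k',T(Y))\subseteq\cX(Y')$, and the fans in $\cX(Y')$ have at most $2^d$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
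We use induction on $n$, for all $N$ and $\Omega$ at once. For $n=0$, the subvariety is a real point or a pair of conjugate points, and the claims are clear. Let $n\geq1$, $\fs=I(Z)$ and $F=k(Z)$.

(1) Suppose first that $\alpha$ is bounded, and that the $f_i$ are nowhere simultaneously positive on $Z(\R)$. Choose $a\in\cO$, positive on $\R^N$, with $af_i>1$ at $\alpha$ for all $i$. At each point of $Z(\R)$, some $af_i-1$ is at most $-1$. A partition of unity and \ref{S5} give $\lambda_i\in\cO$, positive on $\R^N$, with $\sum\lambda_i(af_i-1)\leq-1$ on $Z(\R)$. This inequality then holds at $\alpha$, where the left side is nonnegative. This is a contradiction.

If $\alpha$ is not bounded, apply Proposition~\ref{prop:extension} to the convex hull $V$ of $\cO$. Let $e,\Delta,\mu,U,r$ be the data of Lemma~\ref{lem:newton} for $Z$. Choose a sequence $a$ such that $\psi(f_i)$ and $\psi(\Delta^2)$ exceed $3\psi(|y|^{2a})$, and put $l=6a+4$. By Lemma~\ref{lem:approx}(3), truncation at $l$ changes values of $\psi$ by at most $\psi(|y|^l)$. So for any family of functions $\mu_j\in\cO$, regarded as constants in $k_j$, the polynomial inequalities
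\begin{equation}\label{eq:system}
f_i^{[l]}>2|y|^{2a},\qquad(\Delta^2)^{[l]}>2|y|^{2a},\qquad(|e|^2)^{[l]}<2|y|^{l},\qquad\mu_j^2|y|^2<1
\end{equation}
hold after applying $\psi$. For the third we use $\psi(e_i)=0$, and for the last that $1-\mu_j^2|y|^2$ is the square of a unit. By Corollary~\ref{cor:fields} and Tarski's theorem, there are $j$ and $\beta\in\cX(Y_j)$ such that the $j$th component of \eqref{eq:system} has a solution over $(k_j)_\beta$. By Lemma~\ref{lem:transfer}(1) it has a solution $y\in L$ at some point $b\in Y_j(\R)$. The third inequality forces $y\neq0$.

We now specify the $\mu_j$. By \ref{S5} we can make $\mu_j(b)$ exceed any given continuous function of $b$. In particular it can dominate the constants in Taylor's theorem, the function $\mu$, and the Lipschitz constants of the $f_i$, on the ball of radius $2$ around $b$. For large enough $\mu_j$ the point $x=b+y$ then satisfies
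\[ f_i(x)>|y|^{2a_j},\qquad \Delta(x)^2>|y|^{2a_j},\qquad |e(x)|<2|y|^{3a_j+2}.\]
Consequently $x\in U$ and $|r(x)-x|\leq2\mu(x)|y|^{2a_j+2}$. All $f_i$ are thus positive at $r(x)\in Z(\R)$.

(2) Suppose that $\Phi\subseteq\cX(Z)$ is a fan with $2^{n+1}$ elements. Let $V_0$ be a valuation ring as in \ref{O3}; since $|\Phi|>2$, we have $V_0\neq F$. Let $V$ be the ring generated by $V_0$ and the image of $\cO$. For each $\alpha\in\Phi$, it is the larger of $V_0$ and the convex hull of $\cO$.

If $V=F$, all orderings in $\Phi$ are bounded. Choose a fan with four elements in $\Phi$, and $f,g\in\cO$ taking all four combinations of signs on it. Choose $a\in\cO$ with $af^2>1$ and $ag^2>1$ at these four orderings. The closed set $\{af^2\geq1,\ ag^2\geq1\}\subseteq\R^N$ splits into four disjoint closed parts according to the signs of $f$ and $g$. By \ref{S5} some $u\in\cO$ is positive on one part and negative on the other three. By (1), $u$ is positive at exactly one of the four orderings and negative at the others. This is impossible in a fan.

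If $V\neq F$, Proposition~\ref{prop:extension} gives a single $\psi$ for all orderings in $\Phi$. By density, $\Phi$ extends to a fan of $\widehat F$. Apply Corollary~\ref{cor:fields} to the power series rings. By Lemmas~\ref{lem:transfer}(2) and \ref{lem:stability}(2),
\[ \st\cX(\kappa(\fw),T_j)\leq d+(n-d)=n .\]
Choose $f_0,\dots,f_n\in\cO$ which are simultaneously positive at exactly one element of $\Phi$. By \ref{O2} there are units $g_1,\dots,g_n\in K$ with
\[ \{f_0>0,\dots,f_n>0\}=\{g_1>0,\dots,g_n>0\}\]
in every $\cX(\kappa(\fw),T_j)$. This equality says that finitely many basic sets are empty. By Corollary~\ref{cor:fields} it therefore holds in $\Phi$, with $\psi(g_i)$ in place of $g_i$. But a nonempty subset of $\Phi$ defined by $n$ inequalities has at least two elements, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{ThmA} \& \ref{ThmB}}

Let $\cS$ be the Boolean algebra of subsets of $\R^N$ generated by the sets $\{f>0\}$ with $f\in\cO$. Both theorems will be deduced from the following one.

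\begin{Thm}\label{thm:clopen}
If $S\in\cS$ and $C$ is open and closed in $S$, then $C\in\cS$.
\end{Thm}
\begin{proof}
We use induction on the least dimension of a subvariety containing $S$. Suppose that $C\notin\cS$.

\emph{Step 1: two ultrafilters with the same signs.}
No member of $\cS$ separates $C$ from $S\setminus C$. By Stone duality there are ultrafilters $\fu\ni C$ and $\fu'\ni S\setminus C$ on $\R^N$ that contain the same members of $\cS$. The functions $f$ with $\{f=0\}\in\fu$ form a prime ideal $\fs$, and $\fu$ defines an ordering $\alpha$ of $F=\Frac(\cO/\fs)$. The ultrafilter $\fu'$ defines the same $\fs$ and $\alpha$. Below, ``almost everywhere'' means on a set belonging to both $\fu$ and $\fu'$.

Let $Z$ be a subvariety of least dimension $n$ with $Z(\R)\in\fu$. We may take $Z$ to be of pure dimension. Then $I(Z)\subseteq\fs$, the ideal $\fs$ does not meet $\Sigma_Z$, and $\alpha$ is positive. Some set $\{g=0,f_1>0,\dots,f_s>0\}$ contained in $S$ belongs to $\fu$. By minimality of $n$, we may discard the components of $Z$ on which $g$ does not vanish identically, and those on which $h=f_1\cdots f_s$ does. Then $h\in\Sigma_Z$, and
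\[ C_0=C\cap Z(\R)\cap\{f_1>0,\dots,f_s>0\}\]
is open and closed in $Z(\R)\setminus\{h=0\}$. We have $C_0\in\fu$ and $C_0\notin\fu'$.

\emph{Step 2: the bounded case.}
If $\alpha$ is bounded, then $ah^2\geq1$ almost everywhere for some $a\in\cO$. The set $C_0$ splits the closed set $Z(\R)\cap\{ah^2\geq1\}$ into two disjoint closed parts, one in $\fu$ and one in $\fu'$. By \ref{S5} the sign of an element of $\cO$ separates them, a contradiction.

So $\alpha$ is not bounded. Let $Y$ and $\psi$ be given by Proposition~\ref{prop:extension} for the convex hull of $\cO$. Note that the induction hypothesis applies to subsets of $Y(\R)$.

\emph{Step 3: comparison of $\psi$ with values at points.}
For $t\in\Sigma_Y$ and $\mu\in\cO$, the element $t^2-\mu^2|w|^2$ is the square of a unit in $R$, so it is positive at $\alpha$. Thus $\mu|w|<|t|$ almost everywhere. In particular, the retraction of Lemma~\ref{lem:newton} onto $Y(\R)$ is defined almost everywhere. It writes a point $x$ as $b+y$, where $y\in L$ and $b$ lies on a unique component $Y_j$. We regard $j$, $b$ and $y$ as functions of $x$.

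For any $t_j\in\cO\setminus I(Y_j)$ and any continuous functions $\mu_j\geq0$ we have
\begin{equation}\label{eq:near}
\mu_j(b)\,|y|<|t_j(b)|\quad\text{almost everywhere.}
\end{equation}
Indeed, by Lemma~\ref{lem:approx}(1) and local finiteness of the $Y_j$, we may assume that $t_j=t\in\Sigma_Y$ and $\mu_j$ are independent of $j$. The estimate in Lemma~\ref{lem:newton} gives $\mu'(x)|y|<|t(x)|$ almost everywhere, for every continuous $\mu'$. In particular $|y|<1$ almost everywhere. Since $|t(x)-t(b)|$ is then at most a continuous function of $x$ times $|y|$, we obtain \eqref{eq:near}.

Next we claim that for $P=(P_j)\in\prod_jk_j[y]$,
\begin{equation}\label{eq:sign}
\psi(P)>0\quad\Longrightarrow\quad P_j(b,y)>0\ \text{ almost everywhere.}
\end{equation}
By \eqref{eq:near} we may clear denominators and assume that the coefficients come from $\cO$. Choose a sequence $a$ such that $Q=P-|y|^{2a}$ has $\psi(Q)>0$. For large $l\geq2a$, Lemma~\ref{lem:approx}(1) gives $f/s$ with $f/s-Q\in\fm^{l+1}$ and $f/s>0$ at $\alpha$. Almost everywhere we then have $f(x)/s(x)>0$ and, by \eqref{eq:near}, $|s(x)|\geq|s(b)|/2$. Taylor's theorem gives
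\[ |f(x)-s(x)Q_j(b,y)|\leq\mu_j(b)|y|^{l_j+1}\]
with $\mu_j$ continuous. Using \eqref{eq:near} once more, $Q_j(b,y)>-|y|^{2a_j}$ almost everywhere. This proves \eqref{eq:sign}.

\emph{Step 4: a polynomial model for $C_0$.}
Let $e,\Delta,\mu,U,r$ be the data of Lemma~\ref{lem:newton} for $Z$ and $h$. Then $U=\{H>0\}$ with $H=\Delta^4-\mu^2|e|^2$, and $\psi(H)>0$. The set $\widetilde C=r^{-1}(C_0)$ is open and closed in $U$. Since $r$ is the identity on $Z(\R)\cap U$, we have $\widetilde C\in\fu$ and $\widetilde C\notin\fu'$.

Choose a sequence $a$ with $\psi(H)>3\psi(|y|^{2a})$. Choose $\mu_j\in\cO$ with $\mu_j\geq1$ and
\[ |H(b+y)-H^{[2a_j]}(b,y)|\leq\mu_j(b)|y|^{2a_j+1}\qquad\text{for }b\in Y_j(\R),\ |y|\leq1 .\]
Put $P_j=H^{[2a_j]}-|y|^{2a_j}$ and $P_j'=1-\mu_j^2|y|^2$. Then $\psi(P)>0$ and $\psi(P')>0$. On
\[ E_j=\{(b,y)\in Y_j(\R)\times L: P_j>0,\ P_j'>0\}\]
we have $H(b+y)>0$. So $D_j=\{(b,y)\in E_j:b+y\in\widetilde C\}$ is open and closed in $E_j$.

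We claim that $D_j$ is defined in $Y_j(\R)\times L$ by a Boolean combination of inequalities that are polynomial in $y$, with coefficients in $\cO$. The family $E_j\to Y_j(\R)$ is the pullback of a semialgebraic family along the map $\gamma\colon Y_j(\R)\to\R^p$ given by the coefficients of $P_j$ and $P_j'$. By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, $\R^p$ has a finite semialgebraic partition over each piece $A$ of which the family is semialgebraically trivial. Over $A$ it is thus a finite disjoint union of trivial semialgebraic families with connected fibres. Fix one of them. For $b\in\gamma^{-1}(A)$, its fibre at $\gamma(b)$ is either contained in $D_j$ or disjoint from it. The points $b$ of the first kind form an open and closed subset of $\gamma^{-1}(A)\in\cS$. By induction this subset lies in $\cS$, which proves the claim.

Fix such a formula for $D_j$. It also defines subsets over real closed extensions of $k_j$, and a constructible subset of the real spectrum of $k_j[y]$. We keep the name $D_j$ for these. By Lemma~\ref{lem:transfer}(1), $D_j$ is open and closed in $E_j$ over $(k_j)_\beta$ for all $\beta\in\cX(Y_j)$.

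\emph{Step 5: a description of bounded length.}
The length of the formula for $D_j$ may grow with $j$. To remedy this, apply Corollary~\ref{cor:fields} to the polynomial rings. Since $\psi(PP')\neq0$, we may discard from $W_j$ the primes containing $P_jP_j'$. By Lemmas~\ref{lem:transfer}(2) and \ref{lem:stability}(1), all spaces $\cX(\kappa(\fw),T_j)$ have stability index at most $N$. By \ref{O2} and \ref{O4}, $D_j$ is in each of them a union of $t(N)$ sets defined by $N$ strict inequalities each. Up to squares, the elements occurring here lift to $k_j[y]$, simultaneously for all $\fw\in W_j$.

We obtain finitely many families $g_1,\dots,g_q\in\prod_jk_j[y]$, invertible in $K$, and one Boolean formula in their signs which defines $D_j$ in $\cX(\kappa(\fw),T_j)$ for all $j$ and $\fw$. We include $P$ and $P'$ among the $g_i$, and change signs so that all $\psi(g_i)$ are positive. Let
\[ G_j=\{g_{1,j}>0,\dots,g_{q,j}>0\}\subseteq E_j .\]
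Either $G_j\subseteq D_j$ in all the spaces $\cX(\kappa(\fw),T_j)$, or $G_j\cap D_j=\emptyset$ in all of them. We assume the former. In the other case, replace $D_j$ by $E_j\setminus D_j$ and exchange $\fu$ and $\fu'$ in what follows.

Put $B_j=G_j\setminus D_j$. Let $\omega_j$ be the sum of the squares of a set of generators of $\bigcap_{\fw\in W_j}\fw$, so that $\psi(\omega)=0$. Consider the points of the real spectrum of $k_j[y]$ that lie over $\cX(Y_j)$ and belong to $B_j\cap\{\omega_j=0\}$. None of them has its support in $W_j$. So each is a zero of a polynomial lying in no prime of $W_j$. By compactness of the constructible topology, a single such polynomial $\delta_j$ vanishes at all of them. We may take $\delta_j$ divisible by all $g_{i,j}$.

Let $\beta\in\cX(Y_j)$. Over $(k_j)_\beta$, the semialgebraic set $B_j$ is bounded, and it is closed in $G_j$. A point of its closure at which $\delta_j\neq0$ lies in $G_j$, hence in $B_j$, and so satisfies $\omega_j\neq0$. The \L{}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} now gives $l_j\geq 1$ and $\lambda_j$ with
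\begin{equation}\label{eq:loj}
\delta_j^{2l_j}\leq\lambda_j\,\omega_j\quad\text{on }B_j .
\end{equation}
As $(k_j)_\beta$ is algebraic over $k_j$, we can take $\lambda_j$ to be a square in $k_j$. For fixed $l_j$ and $\lambda_j$, the inequality holds for an open and closed set of orderings $\beta$. Moreover, $\cX(Y_j)$ is compact and $\delta_j$ is bounded on $\{|y|\leq1\}$ by an element of $k_j$. So one pair $(l_j,\lambda_j)$ works for all $\beta$. By Lemma~\ref{lem:transfer}(1), \eqref{eq:loj} then holds over all $b\in Y_j(\R)$ outside the zero set of some $t_j\in \cO\setminus I(Y_j)$.

The family $\delta^{2l}$ is the square of a unit in $K$, so $\psi(\delta^{2l}-\lambda\omega)>0$. By \eqref{eq:near} and \eqref{eq:sign}, almost everywhere we have
\[ t_j(b)\neq0,\qquad(b,y)\in G_j,\qquad\delta_j(b,y)^{2l_j}>\lambda_j(b)\,\omega_j(b,y).\]
By \eqref{eq:loj}, $(b,y)\notin B_j$ and hence $(b,y)\in D_j$. So $x\in\widetilde C$ almost everywhere, which contradicts $\widetilde C\notin\fu'$.
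\end{proof}

To pass to a manifold $M$, embed it as a closed analytic submanifold of some $\R^N$ \cite{Grauert}. By \cite{Cartan}, analytic functions on $M$ extend to $\R^N$, the ideal sheaf of $M$ is generated by finitely many global functions, and $\R^N$ has a basis of Stein neighbourhoods. Hence any finitely many analytic functions on $M$, together with these generators, come from $\cO$ for a suitable $\Omega$. If $M$ is connected of dimension $n$, the component $Z$ of the zero set of the generators that contains $M$ is irreducible of dimension $n$, and $Z(\R)=M$.

\begin{proof}[Proof of Theorem~\ref{ThmA}]
We may assume that $M=\R^N$ and $S\in\cS$. Semianalytic sets are locally connected \cite{Loj}. So a union of components of $S$ is open and closed in $S$, and (1) follows from Theorem~\ref{thm:clopen}.

For (2) it suffices, by taking complements, to treat the closure. Let $f_1,\dots,f_s\in\cO$ define $S$. By \cite[\S 19]{Whitney} there are closed analytic subsets $\Omega=Z_N\supseteq\dots\supseteq Z_{-1}=\emptyset$ with the following properties. Each $Z_i\setminus Z_{i-1}$ is empty or smooth of dimension $i$, each $f_k$ vanishes identically or nowhere on each of its components, and Whitney's condition (b) holds for all pairs. The construction allows $Z_{i-1}$ to be enlarged at each step by a nowhere dense analytic subset of $Z_i$. So we can make all $Z_i$ stable under conjugation.

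The sets $S_i=Z_i(\R)\setminus Z_{i-1}$ belong to $\cS$. They are real analytic manifolds whose tangent spaces are the real points of the complex tangent spaces, so they inherit condition (b). Their connected components form a locally finite family \cite{Loj}, and therefore satisfy the frontier condition \cite[Chapter II, \S5]{GWPL}: the closure of a component is a union of components. Each $f_k$ has constant sign on each component. Hence $S$, and with it $\overline S$, is a union of components of the $S_i$. By Theorem~\ref{thm:clopen}, each $\overline S\cap S_i$ lies in $\cS$, and so does $\overline S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Choose $\Omega$ and $Z$ as above, with $Z(\R)=M$ and with the given functions in $\cO$.

(1) By Theorem~\ref{thm:clopen}, the finitely many level sets of $c$ belong to $\cS$. By Lemma~\ref{lem:transfer}(1), the formulas defining them define a partition of $\cX(Z)$, and so a continuous function $c\colon\cX(Z)\to\Z$. By Theorem~\ref{thm:C}(2) and \ref{O2}, $2^nc$ is the signature of a form $\langle a_1,\dots,a_r\rangle$ with $a_i\in\cO\setminus I(Z)$. By Lemma~\ref{lem:transfer}(1), the same identity holds generically on $M$.

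(2) By Theorem~\ref{thm:C}(2) and \ref{O2}, the given basic set is defined by $n$ inequalities in $\cX(Z)$. Apply Lemma~\ref{lem:transfer}(1) again. Optimality is shown in Example~\ref{ex:optimal}.
\end{proof}

\section{Examples}

We first check that the bounds in Theorem~\ref{ThmB} are sharp, and then illustrate the scope of Theorem~\ref{ThmA}.

\begin{example}\label{ex:optimal}
Let $x_1,\dots,x_n$ be analytic functions on $M$ that form coordinates centred at a point $p$. Let $c$ be the characteristic function of $\{x_1>0,\dots,x_n>0\}$. For $\epsilon\in\{\pm1\}^n$, approach $p$ along the curve $x_i=\epsilon_it^{m_i}$, $t>0$, where $m_1\gg\dots\gg m_n$. Along these curves, each of finitely many given nonzero analytic functions eventually has the sign of its lexicographically lowest monomial. This sign has the form $\pm\epsilon^\nu$, and
\[ \sum_\epsilon\epsilon_1\cdots\epsilon_n\,\epsilon^\nu\in\{0,2^n\}.\]
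The corresponding sum for $c$ equals $1$. So if $mc$ is generically a sum of signs, then $2^n$ divides $m$. If the orthant were generically defined by $n-1$ inequalities $g_i>0$, then $2^{n-1}c=\prod_i(1+\sign g_i)$ would be such a sum, which is impossible.
\end{example}

\begin{example}
Let $S$ be global semianalytic, for instance the zero set of an analytic function. The set of points at which $S$ has local dimension $k$ is global semianalytic. Indeed, with the notation of the proof of Theorem~\ref{ThmA}, the points of local dimension at least $k$ are the points of $S$ in the closure of $\bigcup_{i\geq k}S\cap S_i$.
\end{example}

\begin{example}
Being global semianalytic is still not a local property. The union of the segments $\{(x,x/j):j\leq x\leq j+1\}$, for $j\geq1$, is closed and semianalytic in $\R^2$ and has empty interior. If it were global semianalytic, a nonzero analytic function would vanish on it, and hence on infinitely many lines through the origin. This is impossible.
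\end{example}

\section{Further remarks}

\subsection*{On the signature in L-theory}
Let $M$ be connected of dimension $n\geq 1$, and let $\mathcal M(M)$ be its field of meromorphic functions. The group $\L_0(\mathcal M(M))$ is the Witt group of this field. Taking signatures at points defines a map
\[ \L_0(\mathcal M(M))\longrightarrow\varinjlim_{h\neq0}C_b(M\setminus\{h=0\};\Z),\]
where $C_b$ denotes bounded continuous functions. Theorem~\ref{ThmB} says that its cokernel has exponent exactly $2^n$. For the $C^*$-algebra $A=C_b(M\setminus\{h=0\};\R)$, the analogous map is the isomorphism $\L_0(A)\cong\K_0(A)$ of \cite[Theorem B]{LNS} followed by the rank, and it is onto. Passing from continuous to meromorphic coefficients thus loses only a bounded power of $2$, as in the theorems of Brumfiel \cite{Brumfiel} and Karoubi--Schlichting--Weibel \cite{KSW} for algebraic varieties.

We make no claim about the kernel of this map. Describing it would require replacing nonnegative functions by sums of squares in Theorem~\ref{ThmC}. Our arguments avoid that question by working, as one does for $C^*$-algebras, with the full positive cone.

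\end{document}
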